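\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bF}{\mathbb{F}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Map}{Map}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
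\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Fronts of nearby Lagrangians]{The fronts of nearby Lagrangians cannot be simplified in the target}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k$ we construct a closed exact Lagrangian in the cotangent bundle of a product of two spheres with the following property. A Hamiltonian isotopy reduces its singularities to folds, but after any such isotopy some cotangent fibre meets it with multiplicity greater than $k$. In fact the caustic and the Maxwell set are forced to have strata whose codimension grows linearly with the dimension. The obstruction lies in the groups $K_{4i-2}(\bZ)$ and is nonzero at irregular primes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

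\subsection{Overview}
A closed exact embedded Lagrangian $L$ in the cotangent bundle of a closed manifold $M$ is called \emph{nearby}. By the $h$-principle of \'Alvarez-Gavela \cite{AG}, if a homotopical obstruction vanishes, then a Hamiltonian isotopy reduces the singularities of $L\to M$ to folds. That theorem does not control the number of sheets, or the way in which the folds and sheets meet one another over $M$. In his closing remarks \'Alvarez-Gavela suggests that the rigidity of $L$ is to be found there.

For nearby Lagrangians, Arnold's conjecture predicted that there is no rigidity to find: one sheet should always be enough. The conjecture was recently disproved \cite{OAI}. One may still hope that some universal number of sheets is enough, or at least that a finite list of multisingularities suffices in all dimensions. We prove that both hopes are false. Here is a concrete instance.

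\begin{corollary}\label{691}
There is a nearby Lagrangian $L\subset T^*(S^{21}\times S^{74})$ which is Hamiltonian isotopic to Lagrangians having only folds, such that each of these meets some cotangent fibre with multiplicity at least $23$.
\end{corollary}

A transverse intersection has multiplicity one and a fold has multiplicity two. The reason behind Corollary \ref{691} is that $691$ divides the numerator of the Bernoulli number $B_{12}$. The other irregular primes give the following.

\begin{corollary}\label{unbounded}
Fix $k$. In every sufficiently large dimension there is a nearby Lagrangian which is Hamiltonian isotopic to Lagrangians having only folds, such that each of these meets some cotangent fibre with multiplicity greater than $k$.
\end{corollary}

The Floer homology of these Lagrangians with any fibre has rank one, and their projections are homotopy equivalences. The extra sheets are therefore not forced by the usual Floer theoretic or topological counts.

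\subsection{The depth of a front}
Let $\Lambda\subset J^1M=T^*M\times\bR$ be a closed Legendrian such that $\Lambda\to M$ has only folds. For $q\in M$, let $\mu(q)$ be the number of points of $\Lambda$ over $q$, with folds counted twice. Let $\ell(q)$ be the number of distinct values of the $\bR$ coordinate at these points.

\begin{definition}
The \emph{depth} of $\Lambda$ is the maximum of $\mu(q)-\ell(q)$ over $q\in M$. The depth of a connected exact Lagrangian is that of its Legendrian lift.
\end{definition}

The cusp edges of the front project to the caustic in $M$, and its self-intersections project to the Maxwell set. For a generic front, $\mu(q)-\ell(q)$ is the codimension of the stratum through $q$ in the union of these two hypersurfaces. So the generic depth is at most $\dim M$, and to bound the depth is to allow only finitely many configurations of cusp edges and crossings over a point.

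The depth of a generalized Morse function is defined by the same formula, with birth-death points counted twice and with $\ell$ the number of critical values.

\subsection{Main results}
Throughout the paper $(p,2i)$ is an irregular pair. This means that $p$ is a prime, that $2\le 2i\le p-3$ and that $p$ divides the numerator of $B_{2i}$. In particular $i\geq 6$. We set
\[ m=4i-3,\qquad k=\min(m,\,p-1), \]
and we fix an even integer $d\ge 3m+11$. Note that $k\ge 2i+2$ and $m\le 2p-9$.

\begin{theorem}\label{main}
Let $Z$ be any closed connected manifold, possibly a point, and let $M=S^m\times S^d\times Z$. There is a nearby Lagrangian $L\subset T^*M$, diffeomorphic to $M$, with the following properties.
\begin{enumerate}
\item The Gauss map of $L$ can be rotated until it is transverse to the fibres. Hence $L$ is Hamiltonian isotopic to a Lagrangian which has only folds.
\item Every Legendrian which has only folds and is Legendrian isotopic to the lift of $L$ has depth at least $k$.
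\end{enumerate}
\end{theorem}

\begin{corollary}\label{linear}
For infinitely many $n$ there is a nearby Lagrangian of dimension $n$ whose singularities can be simplified to folds, such that every such simplification has depth greater than $n/8$.
\end{corollary}

The order of growth is optimal, because depth at most $n$ is generic. In the source the $h$-principle lowers the codimension of the singularities to $1$. In the target it is impossible to gain more than a constant factor. The proof also gives a lower bound in parametrized Morse theory, for functions which are framed in the sense of Igusa \cite{I87}.

\begin{theorem}\label{discs}
There is a smooth $D^d$-bundle over $S^m$ on which every fibrewise framed function, having the boundary as its regular top level, has depth at least $k$ on some fibre.
\end{theorem}

\subsection{Earlier work}
That homotopically trivial folds may be impossible to remove was shown by Entov \cite{En} and by Ferrand and Pushkar \cite{FP}. Gromov \cite{Gr} bounded the number of deep multisingularities of smooth maps from below in terms of the topology of the source. Eliashberg and Gromov \cite{EG} brought pseudoisotopy theory to bear on fronts through generating functions. Their program is continued in \cite{ACGK,AGI,AGIS}. The higher torsion of Legendrians defined in \cite{AGIS} is real-valued, whereas the classes used here have finite order.

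The closest work is \cite{OAI}, which constructs a nearby Lagrangian in $T^*(S^9\times S^{N-1})$ that is not Hamiltonian isotopic to the zero section. We use its method for turning a family of homogeneous functions into an embedded Lagrangian, and recall the proof in Section \ref{embedding}. Our torsion class is a variant of the one of Igusa and Klein \cite{IK,I02}. The category $\cA'$ below is the category of expansions studied by Igusa and Waldhausen, see \cite{I02}. The relation between handle slides and triangular matrices goes back to Volodin and to Hatcher and Wagoner \cite{HW}. What is new is the vanishing of the torsion in small depth, and the resulting lower bounds.

\subsection{Idea of the proof}
A generating function for a front with folds gives a family of filtered Morse complexes. Such a family over $S^m$ has a torsion in $K_{m+1}$ of the coefficient ring. We take rational coefficients, so that the changes of basis allowed by the filtration form nilpotent groups over $\bQ$. These groups are invisible to homology mod $p$. As a result, the space of all complexes of depth less than $k$ has no homology mod $p$ in degrees $\ge k$, and its $m$-th integral homology is $p$-divisible. But $K_{m+1}(\bQ)$ has no divisible subgroup, so the torsion vanishes in small depth.

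On the other hand, $K_{m+1}(\bZ)\subset K_{m+1}(\bQ)$ contains an element of order $p$. We realize it by a family of handle slides. This is possible because the stable stems have no $p$-torsion in degrees below $2p-3$.

\subsection{Outline of the paper}
Section \ref{algebra} contains the algebra. In Section \ref{functions} we pass from functions to complexes. In Section \ref{handles} we construct a family of discs with nonzero torsion. In Section \ref{lagrangians} we construct $L$ and prove the results above.

\section{Families of filtered complexes}\label{algebra}

\subsection{Types}
We first record the combinatorics of the critical points of a generalized Morse function.

\begin{definition}
A \emph{type} is a finite set $a$ with a total preorder, whose equivalence classes are called \emph{levels}. Each point $x\in a$ is either \emph{simple} or \emph{double}, and carries a degree $|x|\in\bZ$ and an infinite cyclic group $o_x$.

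A morphism $a\to b$ is a partition of $b$ into the sets of \emph{descendants} of the points of $a$, together with an isomorphism from $o_x$ to the group of each descendant of $x$, subject to the following rules.
\begin{itemize}
\item A simple point has one descendant, which is simple and of the same degree.
\item A double point $y$ has no descendant, or one double descendant of the same degree, or two simple descendants $y^-<y^+$ of degrees $|y|$ and $|y|+1$. In the last case we say that $y$ \emph{splits}.
\item Strict inequalities are inherited by descendants.
\end{itemize}
\end{definition}

Let $\cA$ be the category of types. The weight of a level is its number of points, with double points counted twice. The depth of a type is the sum over its levels of the weight minus one.

Looking at one level at a time, we see that a morphism which is not invertible strictly lowers the depth. Moreover, a type of depth less than $k$ has at most $p-1$ points in each level. Its automorphisms are signed permutations within levels, so they form a group of order prime to $p$.

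\begin{lemma}\label{acyclic}
$H_j(|\cA|;\bZ_{(p)})=0$ for $0<j<2p-3$.
\end{lemma}

\begin{proof}
Let $\cX$ be the groupoid of finite unordered sets of simple points. Let $\cS$ be the groupoid of finite sets of pairs $(y^-,y^+)$ of consecutive degrees with an isomorphism $o_{y^-}\cong o_{y^+}$. Let $\cA'$ have the same objects as $\cX$, a morphism being an injection whose complement is given the structure of an object of $\cS$. The automorphisms of an object of $\cS$ act freely on its injections into a set. Hence $|\cA'|$ is the bar construction $B(|\cX|,|\cS|,*)$ for the action by disjoint union.

The components of $|\cX|$ and $|\cS|$ are classifying spaces of products of signed permutation groups, so they are $\bZ_{(p)}$-acyclic in degrees below $2p-3$. In this range we may therefore replace the bar construction by $B(\pi_0\cX,\pi_0\cS,*)$. This is the nerve of a poset with directed components, since $\pi_0\cS\to\pi_0\cX$ is an injection of free commutative monoids. So the lemma holds for $\cA'$.

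It remains to see that the functor $\cA\to\cA'$ which retains the simple points is a homotopy equivalence. By the swallowing lemma \cite[1.6.5]{Wa}, it is enough to show the following. For each chain $X_0\to\dots\to X_n$ in $\cA'$, the category of its lifts $a_0\to\dots\to a_n$, with morphisms the ladders covering the identity, is contractible.

Deleting the double points which never split along the chain is a natural deformation of this category. After the deletion the sets $a_j$ are determined by the $X_j$, and we are left with the poset of admissible sequences of preorders, ordered by refinement. Fix the first $n$ preorders, and call this sequence $\alpha$. The last preorder must extend a certain strict partial order. Its possible values are the faces of the braid arrangement in a nonempty open convex cone, and they form a contractible poset. The sequences whose first $n$ terms refine $\alpha$ retract onto this poset. Quillen's Theorem A and induction finish the proof.
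\end{proof}

\subsection{The space of complexes}
Let $\cP$ be the dg category of bounded cochain complexes of finite dimensional $\bQ$-vector spaces. We regard dg categories as $\infty$-categories through the dg nerve.

For a type $a$, define a dg category $\cC(a)$ as follows. An object is a collection $(P_x)_{x\in a}$ of objects of $\cP$, with an endomorphism $\delta$ of degree one of $\bigoplus_{x\text{ simple}}P_x$ which strictly raises the level and satisfies $(d+\delta)^2=0$. A morphism is a matrix of graded maps, with entries $P_x\to P'_x$ for all $x$ and entries $P_x\to P'_{x'}$ for simple $x<x'$. We have exact functors
\[ \gr:\cC(a)\to\cP^a,\qquad \tot:\cC(a)\to\cP, \]
which give the collection $(P_x)$ and the complex $\big(\bigoplus_{x\text{ simple}}P_x,\,d+\delta\big)$. The category $\cC(a)$ has a semiorthogonal decomposition with one copy of $\cP$ for each point of $a$. By the additivity theorem \cite{Wa}, the functor $\gr$ induces an equivalence on $K$-theory.

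Both $\cC(a)$ and $\cP^a$ are functors of $a$. Each descendant of $x$ receives the complex $P_x$, except that $P_{y^+}=P_y[-1]$. When $y$ splits, $\delta$ acquires the identity $P_{y^-}\to P_{y^+}$ as a new entry. The functor $\gr$ is natural in $a$. So is $\tot$, through the quasi-isomorphisms given by the inclusion of the old summands.

The objects $o(a)=(o_x\otimes\bQ[-|x|])_{x\in a}$ form a natural section of $\cP^a$. Let $\cE(a)$ be the fibre of $\gr$ over $o(a)$. This is also the homotopy fibre, as $\gr$ is a fibration of dg categories. Explicitly, put
\[ N_a=\bigoplus_{x\text{ simple}}o_x\otimes\bQ[-|x|], \]
and let $\fn_a$ be the graded algebra of its endomorphisms which strictly raise the level. An $n$-simplex of the Kan complex $\cE(a)$ is an element $\delta\in\fn_a\otimes C^*(\Delta^n)$ of degree one with $d\delta+\delta^2=0$, where $C^*$ denotes normalized simplicial cochains. At a vertex $\delta$ we have
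\begin{equation}\label{groups}
\pi_1=1+H^0(\fn_a,[\delta,\cdot]),\qquad \pi_j=H^{1-j}(\fn_a,[\delta,\cdot])\quad\text{for }j\ge2 .
\end{equation}
Let $\cE^h(a)\subset\cE(a)$ be the union of the components on which $\tot$ is acyclic, and set
\[ \cB=\hocolim_{a\in\cA}\cE^h(a). \]
Write $\cB_{<k}$ for the same homotopy colimit taken over the types of depth less than $k$.

\subsection{The torsion class}
We recall some $K$-theory, for which we refer to \cite[Chapters IV--VI]{We}. The group $K_{m+1}(\bZ)=K_{4i-2}(\bZ)$ is finite. Up to a factor of $2$, its order is the numerator of $B_{2i}/4i$. So it contains an element $\beta$ of order $p$. The positive even $K$-groups of finite fields vanish, so localization gives an exact sequence
\[ 0\to K_{m+1}(\bZ)\to K_{m+1}(\bQ)\to\bigoplus_{l\text{ prime}}K_m(\bF_l), \]
in which each $K_m(\bF_l)$ is finite. Let $A$ be the $p$-primary part of the torsion group $K_{m+1}(\bQ)$. Then $\beta\in A$, and \emph{$A$ has no nonzero divisible subgroup}. Indeed, such a subgroup maps to zero in the direct sum, hence is finite.

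Stable operations between $p$-local Eilenberg--Mac Lane spectra vanish in degrees $2,\dots,2p-3$. Since $m+2\le2p-3$, the truncation of $K(\bQ)_{(p)}$ at degree $m+1$ is a product of Eilenberg--Mac Lane spectra. We can therefore fix an infinite loop map
\[ u:\Omega^\infty K(\bQ)\to K(A,m+1) \]
which induces the projection onto $A$ on $\pi_{m+1}$.

\begin{construction}\label{tau}
Let $\Phi(a)$ be the homotopy fibre of $\Omega^\infty K(\cC(a))\to\Omega^\infty K(\cP^a)$ over $o(a)$. It is contractible, and it receives a natural map from $\cE(a)$. Consider
\[ \cB\longrightarrow\hocolim_{\cA}\Phi\xrightarrow{\ \tot\ }\Omega^\infty K(\bQ)\xrightarrow{\ u\ }K(A,m+1). \]
The composite has two null-homotopies. The first comes from the acyclicity of the total complexes. The second is pulled back from $\hocolim\Phi\simeq|\cA|$, where by Lemma \ref{acyclic} a null-homotopy exists and is unique up to homotopy. Their difference is the \emph{torsion class} $\tau\in H^m(\cB;A)$.
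\end{construction}

\begin{proposition}\label{vanishing}
The class $\tau$ evaluates to zero on $H_m(\cB_{<k};\bZ)$.
\end{proposition}

\begin{proof}
In \eqref{groups}, the algebra $H^0(\fn_a)$ is nilpotent. So $\pi_1$ has a finite central series whose quotients are $\bQ$-vector spaces, and the higher groups are $\bQ$-vector spaces. Hence each component of $\cE(a)$ is $\bF_p$-acyclic.

It follows that $H_*(\cB_{<k};\bF_p)$ is the homology of the category of types of depth less than $k$, with coefficients in the functor $\bF_p[\pi_0\cE^h]$. All endomorphisms in this category are invertible. Its homology is computed by the standard spectral sequence whose $E^1_{s,t}$ is a sum, over the isomorphism classes of chains of $s$ non-invertible arrows, of the $t$-th homology of the automorphism group of the chain. These groups have order prime to $p$, so $E^1_{s,t}=0$ for $t>0$. Each arrow lowers the depth, so $E^1_{s,t}=0$ for $s\ge k$.

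Since $m\ge k$, we get $H_m(\cB_{<k};\bF_p)=0$. Thus $H_m(\cB_{<k};\bZ)$ is $p$-divisible. Its image in the $p$-group $A$ is divisible, hence zero.
\end{proof}

\subsection{The Volodin space}\label{volodin}
Let $\cW$ be the poset of total preorders on $\{1,\dots,r\}$, ordered by refinement. It has a least element. For $a\in\cW$, let $T_a\subset GL_r(\bZ)$ be the group of matrices $1+n$ with $n_{jl}=0$ unless $j>l$ in $a$. Set
\[ X_r=\hocolim_{\cW}BT_a,\qquad V_r=\hocolim_{\cW}\,T_a\backslash GL_r(\bZ). \]
Then $V_r$ is the homotopy fibre of $X_r\to BGL_r(\bZ)$. It is the nerve of the poset $\cV$ of pairs $(a,T_a\gamma)$.

The space $X_r$ is equivalent to the union of the $BT_a$ inside $BGL_r(\bZ)$. Indeed, the preorders $a$ for which $BT_a$ contains a given simplex of the union are those extending a partial order, and these form a contractible poset. Suslin's theorem \cite{Su} says that $X=\bigcup_rX_r$ is acyclic and that $X\to BGL(\bZ)\to BGL(\bZ)^+$ is a homotopy fibration. In particular $\pi_mX=K_{m+1}(\bZ)$. We fix $r$ and a map
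\[ f:S^m\to V_r \]
whose projection to $X_r$ represents $\beta$. Increasing $r$, we assume that this projection is null-homologous.

Now take an acyclic complex $C_0$ on some type with only simple points, and an integer $e$. Define a type $\widehat a$ as follows. Above the points of $C_0$ place one level of $r$ simple points of degree $e$. Above these place $r$ simple points of degree $e+1$, ordered by $a$. A matrix $\gamma\in GL_r(\bZ)$ gives the acyclic complex
\[ C_\gamma=C_0\oplus\big(\bQ^r[-e]\xrightarrow{\gamma}\bQ^r[-e-1]\big), \]
and $t\in T_a$ gives an isomorphism $C_\gamma\to C_{t\gamma}$. This defines a map $\iota:V_r\to\cB$.

\begin{proposition}\label{value}
For all $C_0$ and $e$, we have $\langle\tau,\iota_*f_*[S^m]\rangle=\pm\beta$.
\end{proposition}

\begin{proof}
Since $\Phi(\widehat a)$ is contractible, there is a canonical path in $\Omega^\infty K(\cC(\widehat a))$ from $C_\gamma$ to the object with $\delta=0$. Its image under $\tot$ has both ends at fixed points, so it gives a map $V_r\to\Omega^{\infty+1}K(\bQ)$. As $|\cW|$ is contractible, $\iota^*\tau$ is the composite of this map with $\Omega u$, up to sign.

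On $\cC(\widehat a)$ there is a cofibre sequence of functors $\mathrm{sub}\to\tot\to\mathrm{quo}$, natural in $a$, where $\mathrm{sub}$ is the subcomplex on the top $r$ points. On $C_\gamma$ the quotient is constant and the middle term is acyclic. So the whole sequence is trivialized over $V_r$, and $\mathrm{sub}$ is trivialized by $\gamma$. By additivity, our map is the sum of the analogous maps for $\mathrm{sub}$ and $\mathrm{quo}$. The second is constant.

The first compares two null-homotopies of $V_r\to X_r\to\Omega^\infty K(\bQ)$. One comes from the description of $V_r$ as a homotopy fibre. The other is pulled back from a null-homotopy on $X_r$. After composing with $u$, two null-homotopies on $X_r$ differ by a class in $H^m(X_r;A)$, and such a class vanishes on $f$. So we may use instead the null-homotopy of $X\to BGL(\bZ)^+$. The comparison is then Suslin's isomorphism followed by $K_{m+1}(\bZ)\to A$.
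\end{proof}

\section{Families of functions}\label{functions}

\subsection{Tame families}
Let $B$ be a compact polyhedron. Consider a family of smooth functions $F_b:\bR^N\to\bR$, depending continuously on $b\in B$ in the $C^\infty$ topology. We call it \emph{tame} if the following hold.
\begin{itemize}
\item Outside a fixed ball, $|\nabla F_b|$ is bounded below by a positive constant.
\item For $C$ large, $H^*(\bR^N,\{F_b<-C\};\bZ)$ is infinite cyclic and concentrated in one degree $\nu$.
\end{itemize}
The family is \emph{generalized Morse} if every critical point is nondegenerate or of birth-death type. Its depth is the largest depth of an $F_b$.

\begin{proposition}\label{classifying}
A tame generalized Morse family $F$ determines a homotopy class of maps $\varphi_F:B\to\cB$, which is natural under pullback. If $F$ has depth less than $k$, then $\varphi_F$ factors through $\cB_{<k}$.
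\end{proposition}

The proof occupies the next two subsections. We write $\tau(F)=\varphi_F^*\tau$. By naturality, $\tau(F)$ is invariant under homotopies of tame generalized Morse families.

\subsection{The type of a small simplex}
For $b\in B$, take disjoint small balls around the critical points of $F_b$. Over a small closed neighborhood of $b$, all critical points lie in the interiors of the concentric balls of half the radius, and the critical values issuing from different critical values of $F_b$ stay in disjoint intervals. The ball around a nondegenerate point contains one critical point. The ball around a birth-death point contains none, or one birth-death point, or a nondegenerate pair $y^\pm$. Such a pair has consecutive indices, satisfies $F(y^-)<F(y^+)$ and has incidence number $\pm1$. Cover $B$ by the interiors of finitely many of these neighborhoods.

Let $\sigma:\Delta\to B$ be a singular simplex of very small diameter. If a ball contains a degenerate critical point over some point of $\sigma$, then all its critical points over $\sigma$ form one \emph{branch}. Otherwise each continuous sheet of critical points in the ball is a branch. To each branch attach the smallest interval containing its critical values. The levels are the components of the union of these intervals.

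The double points of $a(\sigma)$ are the branches of the first kind, together with the pairs of sheets which lie in the same ball and in the same level. The remaining branches are the simple points. The degree is the Morse index, where for a double point we take the smaller one, and $o_x$ is the orientation group of the corresponding negative space. Finally we add a simple point $*$, alone in a new lowest level, with $|*|=\nu-1$ and $o_*=H^\nu(\bR^N,\{F<-C\};\bZ)$.

The lengths of the levels tend to zero with the diameter of $\sigma$. So for small $\sigma$ the critical points belonging to a double point are very close to each other, and $a(\sigma)$ does not depend on the neighborhood used. Moreover, \emph{no gradient trajectory joins distinct points of the same level}. Indeed, they lie in different balls, and $F$ increases by a definite amount along any trajectory that leaves a ball.

Passing to a face $\sigma'$ gives a morphism $a(\sigma)\to a(\sigma')$. When $y$ splits, the isomorphism $o_y\cong o_{y^+}$ is given by the incidence number. In the same way, if $\sigma$ lies in the chosen neighborhood of $b$, then $a(\sigma)$ receives a morphism from the type of $F_b$. Hence the depth of $a(\sigma)$ is at most that of $F$.

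\subsection{Cochain models}
For a closed subset $Y\subset\Delta\times\bR^N$, let $\Gamma_Y$ be the complex of sheafified singular $\bQ$-cochains supported in $Y$. These sheaves are flabby, so for $Y\subset Y'$ the quotient $\Gamma_{Y'}/\Gamma_Y$ computes cohomology with supports in $Y'\setminus Y$.

Let $x\ne*$ be a simple point in the level $j$, and let $W_x$ be the union over $\Delta$ of its ascending manifolds. Define
\[ \Gamma_{>j}=\bigcup_c\Gamma_{\{F\ge c\}},\qquad \Gamma_x=\bigcup_c\Gamma_{W_x\cup\{F\ge c\}}, \]
where $c$ decreases to the top of the level $j$. The sets $W_x\cup\{F\ge c\}$ are closed, since there are no trajectories within the level. By the Thom isomorphism, the cohomology of $\Gamma_x/\Gamma_{>j}$ is $o_x\otimes\bQ$, in degree $|x|$.

For a double point $y$ we work only over the open subset of $\Delta$ where $y$ consists of a pair $y^\pm$. There we define $\Gamma_{y^+}\subset\Gamma_{y^-}$ in the same way, using the supports
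\[ W_{y^+}\cup\{F\ge c\}\ \subset\ W_{y^-}\cup W_{y^+}\cup\{F\ge c\}. \]
The quotient $\Gamma_{y^-}/\Gamma_{y^+}$ has no cohomology below degree $|y|$, and it has a Thom class in that degree.

Let $N'\subset N_{a(\sigma)}$ be the sum of the summands other than that of $*$. An \emph{$n$-model} over $\sigma$ consists of an $n$-simplex $\delta$ of $\cE(a(\sigma))$ together with the following data.
\begin{itemize}
\item A $C^*(\Delta^n)$-linear chain map
\[ z:\big(N'\otimes C^*(\Delta^n),\,d+\delta\big)\to\Gamma_{\{F\ge-C\}}\otimes C^*(\Delta^n) \]
which sends each $o_x$ into $\Gamma_x\otimes C^*(\Delta^n)$. At each vertex, $z|_{o_x}$ must represent the Thom class modulo $\Gamma_{>j}$, and $z\delta|_{o_*}$ must represent the inclusion of $o_*$ into rational cohomology.
\item For each double point $y$, a map $z_y:o_y\to\Gamma_{y^-}\otimes C^*(\Delta^n)$ of degree $|y|$ which is a cocycle modulo $\Gamma_{y^+}$ and represents the Thom class at each vertex.
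\end{itemize}
The models form a simplicial set $\Mod(\sigma)$.

\begin{lemma}
Every model over $\partial\Delta^n$ extends over $\Delta^n$, so $\Mod(\sigma)$ is contractible. In every model, $\delta$ lies in $\cE^h(a(\sigma))$.
\end{lemma}

\begin{proof}
We construct the extension level by level, starting from the top. The inductive hypothesis is that on the part $N_{>j}$ of $N'$ above the level $j$, the map $z$ is a quasi-isomorphism to $\Gamma_{>j}$ at each vertex. For the top level both sides are acyclic, by tameness.

Let $x$ be a simple point in the level $j$. To choose $\delta$ and $z$ on a generator of $o_x$ is to choose a cocycle of degree $|x|$ in the mapping cone of
\[ z:N_{>j}\otimes C^*(\Delta^n)\to\Gamma_x\otimes C^*(\Delta^n), \]
with prescribed classes at the vertices. At a vertex the cone is quasi-isomorphic to $\Gamma_x/\Gamma_{>j}$, which settles the case $n=0$. For $n\ge1$, restriction of the cone to $\partial\Delta^n$ is surjective, and its kernel is the cone at a vertex shifted by $n$. So the obstruction to extending lies in $H^{|x|+1-n}(\Gamma_x/\Gamma_{>j})$. This group vanishes for $n\ge2$. For $n=1$ the obstruction is the difference of the classes at the two ends, which is zero.

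By Morse theory, the Thom classes of the simple points of a level form a basis for the relative cohomology of the sublevel sets on its two sides. The double points contribute nothing. The five lemma now carries the inductive hypothesis to the next level.

At the end, $z$ is a quasi-isomorphism on $N'$. The same obstruction argument extends $\delta|_{o_*}$ and each $z_y$, because the relevant complexes have no cohomology below the degree in question. The point $*$ kills the cohomology of $N'$, so the total complex is acyclic.
\end{proof}

A model restricts to any face $\sigma'$. If $y$ splits there, we put $z=z_y$ on $o_{y^-}$ and $z=dz_y$ on $o_{y^+}$. The support conditions persist, because passing to a face can only lower the top of a level. The new $\delta$ is the image of the old one under $\cE(a(\sigma))\to\cE(a(\sigma'))$. Taking homotopy colimits over the small simplices, we obtain
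\[ B\simeq\hocolim_\sigma\Mod(\sigma)\longrightarrow\hocolim_\sigma\cE^h(a(\sigma))\longrightarrow\cB . \]
This is $\varphi_F$. Its homotopy class does not change if we use only smaller simplices, and the construction commutes with pullback. This proves Proposition \ref{classifying}.

\subsection{Framings}
Consider a smooth generalized Morse family whose birth-death points are transversally unfolded. A \emph{framing} is a continuous choice of an orthonormal basis of the nonpositive eigenspace of the Hessian at each critical point. At a birth-death point, the last vector must span the kernel and point in the direction in which the cubic term is positive \cite{I87}. We use the following form of the contractibility of the space of framed functions.

\begin{theorem}[Eliashberg--Mishachev \cite{EM}]\label{framed}
Let $B$ be a compact manifold and let $Y\subset B\times\bR^N$ be a closed subset with bounded complement. A framed family defined near $Y$ agrees near $Y$ with a framed family defined on all of $B\times\bR^N$.
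\end{theorem}

It follows that every smooth tame family agrees outside a compact set with a framed one. If two framed families are homotopic through tame families, then they have the same torsion. To see this, apply the theorem over $B\times[0,1]$, relative to the two ends and to the complement of a large ball.

We also need to know when a given family can be framed. Let $\Sigma$ be its critical manifold and let $\Sigma_j$ be the closure of the part of index $j$, with negative eigenbundle $E_j$. Along the birth-death points $E_{j+1}=E_j\oplus\bR$. So for $I$ large the bundles $E_j\oplus\bR^{I-j}$ glue to a bundle $\eta$ over $\Sigma$.

\begin{lemma}\label{canframe}
If $\dim B=m$, all indices exceed $m+1$ and $\eta$ is stably trivial, then the family admits a framing.
\end{lemma}

\begin{proof}
A framing is a trivialization of $\eta$ whose last $I-j$ vectors are the standard ones over $\Sigma_j$. Since $I>m$, the bundle $\eta$ has a trivialization. For $j=I,I-1,\dots$ we deform its $j$-th vector to the standard one over $\bigcup_{l<j}\Sigma_l$, keeping the later vectors standard wherever they are required to be. This is possible because, whenever that set is nonempty, the vector moves in a sphere of dimension $j-1>m$.
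\end{proof}

\section{Families of discs}\label{handles}

\subsection{Homogeneous functions}
Fix a quadratic form $G_0$ of index one on $\bR^{d+1}$. The set $\{G_0\le0\}\cap S^d$ consists of two caps $D_0$ and $D'$. Identify $S^d\setminus D'$ with $\bR^d$ so that the unit ball lies in the interior of $D_0$.

Let $\cD$ be the space of smooth closed $d$-discs in $\bR^d$ which contain the unit ball in their interior, based at $D_0$. The space of embeddings of $D_0$ which fix the unit ball is contractible. So $\cD$ is the classifying space of the pseudoisotopy group of $S^{d-1}$, and it is simply connected by Cerf's theorem \cite{Ce}.

Given a compact family $D_b\in\cD$, choose functions $g_b:S^d\to\bR$ with regular value $0$ and with $\{g_b\le0\}=D_b\sqcup D'$. The set of choices is convex. Put
\[ G_b(w)=|w|^2g_b(w/|w|). \]
Then $|\nabla G_b(w)|\ge c|w|$ for some $c>0$. We cut $G_b$ off in a small ball $|w|\le2\varepsilon$, so that it vanishes for $|w|\le\varepsilon$ and has gradient of norm less than $1$ on that ball. The resulting family is tame, with $\nu=1$.

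Let $Q$ be a nondegenerate quadratic form in additional variables, possibly none. For a family over a compact manifold, take the torsion of any framed family homotopic to $G\oplus Q$ through tame families. By Theorem \ref{framed} this class is well defined and natural in $B$. Every finite complex is homotopy equivalent to a compact manifold, so we obtain a homomorphism
\[ \tau_Q:H_m(\cD;\bZ)\to A. \]

To compute it, let $h$ be a smooth function on $\bR^{d+1}$ which equals $|w|$ for $|w|\ge\varepsilon$ and whose only critical point is a nondegenerate minimum at the origin. For $\theta\in S^d$ and $\rho\geq 2\varepsilon$ we have
\begin{equation}\label{cone}
(G_b+h)(\rho\theta)=\rho^2g_b(\theta)+\rho .
\end{equation}
This has a critical point in $\rho$ exactly when $g_b(\theta)<0$. That point is a nondegenerate maximum, with value $-1/(4g_b(\theta))$. So apart from its minimum at the origin, $G_b+h$ is the stabilization by one negative square of an increasing function of $g_b$ on $\{g_b<0\}$. In particular, if $g_b$ is framed on $D_b\sqcup D'$, then $G+h$ is framed, with the radial direction as first vector.

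\subsection{Realizing handle slides}
Set $\lambda=m+3$. Fix a handlebody $W_0\subset\bR^d$, containing the unit ball in its interior, with one $0$-handle and $r$ oriented handles of index $\lambda$. For $a\in\cW$, let $\cH(a)$ be the space of pairs $(D,\xi)$ of the following kind.
\begin{itemize}
\item $D\subset\bR^d$ is a compact smooth domain containing $W_0$ in its interior.
\item $\xi$ is a gradient-like vector field on the cobordism $D\setminus\operatorname{int}W_0$, fixed near $\partial W_0$. It has exactly $r$ zeros $x_1,\dots,x_r$, all hyperbolic of index $\lambda+1$, each equipped with a basis of its stable subspace.
\item There is no trajectory from $x_l$ to $x_j$ unless $l<j$ in $a$.
\item $D$ is acyclic.
\end{itemize}
The domain $D$ and its boundary are simply connected, so $D\in\cD$ by the $h$-cobordism theorem. Refining $a$ enlarges $\cH(a)$. The attaching classes of the $r$ upper handles are the rows of a matrix $\gamma\in GL_r(\bZ)$, which is well defined up to left multiplication by $T_a$.

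\begin{lemma}\label{slides}
The map $\pi_0\cH(a)\to T_a\backslash GL_r(\bZ)$ is a bijection. For $1\le j\le m$, the groups $\pi_j$ of each component of $\cH(a)$ are finite of order prime to $p$.
\end{lemma}

\begin{proof}
Cut the cobordism along hypersurfaces transverse to $\xi$ which separate the levels of $a$. The space of such cuts is contractible. Forgetting the levels one at a time, from the top, gives a tower of fibrations by isotopy extension.

Consider the fibre over a domain $W$, for a level with $s$ points. A framed zero determines a parametrization of its stable disc up to contractible choice. Conversely, the parametrized discs determine the cobordism and the field up to contractible choice, since the flow shrinks the cobordism onto a regular neighborhood of $\partial W$ and the discs. So the fibre is equivalent to the space of $s$ disjoint neat embeddings
\[ (D^{\lambda+1},S^\lambda)\to(\bR^d\setminus\operatorname{int}W,\,\partial W). \]
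The domain $W$ has a spine of dimension at most $\lambda+1$, and $2(\lambda+1)+m+2<d$. Hence, in families of dimension at most $m+2$, maps of discs can be made disjoint embeddings which miss the spine. Through degree $m+1$, the fibre therefore has the homotopy groups of
\[ \Map\big((D^{\lambda+1},S^\lambda),(\bR^d,W)\big)^s\simeq\Map(S^\lambda,W)^s . \]

We need only the components where the rows chosen so far are part of a basis of $\bZ^r$. There $W$ is homotopy equivalent to a wedge of $\lambda$-spheres. The set $\pi_0\Map(S^\lambda,W)$ is $\bZ^r$ modulo the earlier rows. Loops in the base act trivially on it, since they fix $W_0$. This gives the first claim. For $1\le j\le m+1=\lambda-2$, the group $\pi_j\Map(S^\lambda,W)$ is a finite sum of copies of the $j$-th stable stem. As $j<2p-3$, it is finite of order prime to $p$. This gives the second claim.
\end{proof}

\subsection{A spherical class with nonzero torsion}

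\begin{proposition}\label{spherical}
There is a class $\alpha\in\pi_m\cD$ such that $\tau_Q(\alpha)\ne0$ for every $Q$.
\end{proposition}

\begin{proof}
Represent $f:S^m\to V_r$ by an order-preserving map from the face poset of a triangulated sphere to $\cV$. By Lemma \ref{slides}, each element of $\cV$ names a component of some $\cH(a)$. Let $Y$ be the homotopy colimit of these components over the face poset. They are $\bZ_{(p)}$-acyclic through degree $m$, so $Y\to S^m$ is an isomorphism on $\bZ_{(p)}$-homology through degree $m$. Choose $\zeta\in H_m(Y;\bZ)$ whose degree over $S^m$ is prime to $p$.

Forgetting $\xi$ gives a map $Y\to\cD$. Since $\cD$ is simply connected and $Y$ is $\bZ_{(p)}$-acyclic below degree $m$, the map $Y\to\cD_{(p)}$ lifts to the $(m-1)$-connected cover. By the Hurewicz theorem, after multiplying $\zeta$ by an integer prime to $p$, its image in $H_m(\cD)$ comes from a class $\alpha\in\pi_m\cD$.

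It remains to compute $\tau_Q(\alpha)$, for which we work over a compact family in $Y$ carrying $\zeta$. A point of $Y$ gives a chain $a_0\le\dots\le a_n$, barycentric coordinates $t_0,\dots,t_n$ and a pair $(D,\xi)\in\cH(a_0)$. For each preorder $a$ fix a vector of critical values inducing it, and average these vectors with the weights $t_j$. The result respects the trajectories of $\xi$. So by rearrangement of critical points there is a Lyapunov function $g$ for $\xi$ with these critical values and with $g=0$ on $\partial D$. Such functions form a convex set, hence can be chosen continuously.

On $W_0\sqcup D'$ we take a fixed framed Morse function, whose two minima have one common value and whose $r$ points of index $\lambda$ have another. By \eqref{cone}, $F=(G+h)\oplus Q$ is a framed Morse family, and so is any close smooth approximation of it. Thus $\tau_Q(\alpha)=\langle\tau(F),\zeta\rangle$.

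All the types of $F$ have the form $\widehat a$ of Section \ref{volodin}, with $e=\lambda+1+\operatorname{ind}Q$. Here $C_0$ is the fixed acyclic complex on $*$, the origin and the two critical points coming from the minima of $g$. The degrees do not decrease with the level, so $\fn_{\widehat a}$ vanishes in negative degrees. Its part of degree zero consists of maps among the top $r$ points and a map from $*$ to the origin, and no nonzero such map commutes with $\delta$. By \eqref{groups}, the component of each $C_\gamma$ in $\cE^h(\widehat a)$ is contractible. Hence $\varphi_F$ is determined by the components in which the models lie.

By \eqref{cone}, the incidence matrix of $F$ is that of $g$, up to an overall sign which we absorb into the orientations. Within a short level there are no trajectories for any field on the segment joining two given gradient-like fields. So this matrix, modulo $T_a$, may be computed using $\xi$. Therefore $\varphi_F=\iota\circ\psi$, where $\psi$ assigns to a small simplex $\sigma$ the element of $\cV$ given by its preorder and by the matrix $\gamma$.

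Let $\psi'(\sigma)\in\cV$ be the image of the largest element of the face poset whose barycentric coordinate exceeds $1/(2m+2)$ throughout $\sigma$. The map $\psi'$ represents $Y\to S^m\to V_r$. By the choice of critical values, $\psi'(\sigma)\le\psi(\sigma)$ for all small $\sigma$, so $\psi$ and $\psi'$ are homotopic. Proposition \ref{value} now shows that $\tau_Q(\alpha)$ is a multiple of $\beta$ by an integer prime to $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discs}]
Take the bundle of discs $D_b$ given by $\alpha$. Let $g_b$ be a framed function on it, normalized to vanish on the boundary. Extend it to $S^d$ with a single critical point in $D'$, a minimum lying below all other critical values. By \eqref{cone}, $G+h$ is framed and has the same depth as $g$. Its torsion is nonzero, so by Propositions \ref{vanishing} and \ref{classifying} the depth is at least $k$.
\end{proof}

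\section{Nearby Lagrangians of large depth}\label{lagrangians}

\subsection{The embedding}\label{embedding}
Represent $\alpha$ by a smooth family such that $G_b$ is the cut-off form $G_0$ for $b$ outside a closed disc $U\subset S^m$. Choose $\chi:S^m\to\bR$ without critical points in $U$. For $\kappa\geq 0$ define
\[ F(b,v;w)=e^{\kappa\chi(b)}\big(G_b(w)-\langle v,w\rangle\big),\qquad (b,v)\in S^m\times S^d,\quad w\in\bR^{d+1}. \]
This family is homotopic to $G$ through tame families. The next lemma is the argument of \cite{OAI}.

\begin{lemma}
For $\kappa$ large, $F$ generates a nearby Lagrangian $L_\alpha\subset T^*(S^m\times S^d)$. It is diffeomorphic to $S^m\times S^d$, and its projection is a homotopy equivalence.
\end{lemma}

\begin{proof}
The fibrewise critical equation is $\nabla G_b(w)=v$, and its solutions lie outside the cut-off region. It is cut out transversally, since varying $v$ gives $v^\perp$ and rescaling $w$ gives $v$. Each ray contains exactly one point with $|\nabla G_b|=1$. So $(b,w/|w|)$ identifies the critical manifold with $S^m\times S^d$. The projection preserves $b$ and is a diffeomorphism on the spheres over $b\notin U$, hence is a homotopy equivalence.

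We have an exact Lagrangian immersion, and must show that it is injective over $U$. Suppose that $w$ and $w'$ give the same covector at $(b,v)$. The components along $S^d$ show that $w-w'=sv$ for some $s\in\bR$. By Euler's identity, $G_b(w)-\langle v,w\rangle=-\frac12\langle v,w\rangle$ at a critical point. The components along $S^m$ then give
\[ \tfrac12\kappa s\,d\chi=\partial_bG_b(w)-\partial_bG_b(w'). \]
The right side has norm at most $C|s|$, with $C$ independent of $\kappa$. Since $|d\chi|$ is bounded below on $U$, we get $s=0$ when $\kappa$ is large.
\end{proof}

\subsection{The Gauss map}

\begin{lemma}\label{gauss}
After multiplying $\alpha$ by a power of $2$, the vertical distribution along $L_\alpha$ is homotopic through Lagrangian distributions to one transverse to $L_\alpha$.
\end{lemma}

\begin{proof}
Let $n=m+d$, which is odd. Since $m$ is odd, $L_\alpha$ is parallelizable. So the vertical distribution is a map $L_\alpha\to U_n/O_n$. Outside $U\times S^d$ it takes values in the contractible set of planes transverse to $\bR^n$. It therefore defines an element
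\[ \omega\in\pi_m\Map(S^d,U_n/O_n)=\pi_m(U_n/O_n)\oplus\pi_n(U_n/O_n). \]
This element does not depend on $\kappa$, since varying $\kappa$ gives a regular homotopy. It vanishes in $U/O$, because a Lagrangian immersion with a generating function has trivial stable Gauss map \cite{Gi}.

For $n$ odd, the cohomology of $SU_n/SO_n$ with coefficients in $\bZ[\frac12]$ is an exterior algebra on stable generators of degrees $5,9,\dots,2n-1$, see \cite{MT}. So $U_n/O_n\to U/O$ is an isomorphism on homotopy groups away from $2$ through degree $n$, and $\omega$ is killed by some $2^j$. Replace the family by $2^j$ copies of itself, placed in disjoint discs inside $U$. This multiplies both $\alpha$ and $\omega$ by $2^j$.
\end{proof}

Since $p$ is odd, the new $\alpha$ still satisfies Proposition \ref{spherical}.

\subsection{Proofs of the main results}
We use the persistence of generating functions \cite{Ch}, in the form given in \cite[\S4.1]{EG} for functions which are fibrations at infinity. Tame families are of this kind. If such a function $F$ generates a closed Legendrian $\Lambda_0$, and $\Lambda_t$ is a Legendrian isotopy, then for some $Q$ there is a compactly supported deformation of $F\oplus Q$ which generates $\Lambda_t$.

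\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be the product of $L_\alpha$ with the zero section of $T^*Z$. Lemma \ref{gauss} gives the rotation of the Gauss map. The main theorem of \cite{AG} states that a Lagrangian admitting such a rotation is Hamiltonian isotopic to one with only folds. This proves (1).

Let $\Lambda$ be as in (2). It is generated by a family $F'$ homotopic to $G\oplus Q$ through tame families. Since $\Lambda$ has only folds, $F'$ is generalized Morse, and it has the same depth as $\Lambda$. Adding negative squares to $Q$, we may assume that all its indices exceed $m+1$.

The projection $\Lambda\to M$ is a homotopy equivalence, so the bundle $\eta$ of $F'$ is pulled back from a bundle $\eta_0$ over $M$. Choose a smooth map $j:S^m\to M$, homotopic to twice the inclusion of the first factor, and transverse to the projections of $\Lambda$ and of its fold locus. As $m\equiv1\pmod4$, the group $\pi_mBO$ has order at most $2$. So $j^*\eta_0$ is stably trivial, and by Lemma \ref{canframe} the family $j^*F'$ can be framed. Therefore
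\[ \langle\tau(j^*F'),[S^m]\rangle=2\tau_Q(\alpha)\ne0 . \]
By Propositions \ref{vanishing} and \ref{classifying}, $j^*F'$ has depth at least $k$. Hence so does $\Lambda$.
\end{proof}

\begin{proof}[Proof of the corollaries]
A Hamiltonian isotopy lifts to a Legendrian isotopy, and a point of depth at least $k$ has $\mu(q)\ge k+1$. For the pair $(691,12)$ we have $m=k=21$ and may take $d=74$. The number $\mu(q)$ is odd, since the projection has degree $\pm1$. This gives Corollary \ref{691}.

There are infinitely many irregular primes, and each $B_{2i}$ accounts for finitely many of them. So $i$, and with it $k$, can be taken arbitrarily large. Taking $Z$ to be a torus gives Corollary \ref{unbounded}. Taking $Z$ to be a point and $d=3m+11$ gives $n=16i-1$ and $k\ge2i+2>n/8$, which is Corollary \ref{linear}.
\end{proof}

\subsection{Final remarks}

\begin{remark}
The proof finds a point of depth at least $k$ on every generic $m$-sphere in the homotopy class of $j$. When $m\le p-1$, as happens for $p=691$, we have $k=m$. This is the largest depth that a generic $m$-parameter family can have.
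\end{remark}

\begin{remark}
Our lower bounds concern representatives whose singularities are folds, which are those produced by the $h$-principle. We have not excluded that $L$ has a representative with few sheets and with higher singularities. To do so along these lines, one would need to extend Construction \ref{tau} over the moduli of those singularities.
\end{remark}

\end{document}
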